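\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\title[The mean curvature at neck pinch singularities of LMCF]{The mean curvature blows up at a neck pinch of Lagrangian mean curvature flow exactly when the neck pinch is nondegenerate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the mean curvature is unbounded at a neck pinch singularity of Lagrangian mean curvature flow of surfaces if and only if the neck pinch is nondegenerate, and in that case we find its exact asymptotics. We also construct degenerate neck pinches. In particular, there is an embedded torus in $\R^4$ whose mean curvature flow becomes singular in finite time with bounded mean curvature.
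\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}

The conjectures of Thomas--Yau \cite{TY} and Joyce \cite{Joyce} propose to use mean curvature flow to break a Lagrangian in a Calabi--Yau manifold into special Lagrangian pieces. The breaking should take place at \emph{neck pinch singularities}, where a Lawlor neck shrinks to a point and leaves two transverse planes behind. A Lawlor neck is minimal, so it is not clear whether the speed of the flow has to blow up together with its curvature.

This is a case of the extension problem, which asks whether a mean curvature flow can be continued as long as its mean curvature is bounded. Li--Wang \cite{LW} showed that it can for closed embedded surfaces in $\R^3$, and Stolarski \cite{St} gave counterexamples among hypersurfaces of dimension at least $7$. Recently Stolarski--Su \cite{SSa,SSb} constructed Lagrangian neck pinches with bounded mean curvature in $\C^n$ for every $n\geq3$. Their estimates use weights with exponent in $(0,n-2)$ and do not apply to surfaces, where the harmonic function separating the two ends of the neck grows logarithmically.

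For surfaces, building on work of Neves \cite{Neves}, Lotay--Schulze--Sz\'ekelyhidi \cite{LSS} proved that the tangent flow at a neck pinch is unique and that the flow is close to a Lawlor neck at all late times. Sz\'ekelyhidi \cite{Sz} singled out the \emph{nondegenerate} neck pinches, and showed that they exist and are stable. Lotay--Oliveira \cite{LO} then proved that at a nondegenerate neck pinch at time $T$,
\begin{equation}\label{eq:LO}
(T-t)^r\sup|H|\to\infty\quad\text{for every }r<\tfrac12 .
\end{equation}
This leaves open the true rate, the behaviour at degenerate neck pinches, and whether those occur at all. We answer these three questions.

\subsection{Main results}

The terminology is recalled in Section \ref{sec:prelim}. We write $f\sim g$ if $f/g\to1$, and $\gamma$ for Euler's constant.

\begin{theorem}\label{thm:main}
Let $(L_t)_{t\in[0,T)}$ be a graded, rational Lagrangian mean curvature flow with uniformly bounded area ratios in a compact Calabi--Yau manifold $X$ of real dimension $4$. Suppose that it has a neck pinch at $(x_0,T)$ whose two planes meet at the angle $\phi\in(0,\frac\pi2]$. Let $B$ be a sufficiently small ball about $x_0$.
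\begin{enumerate}
\item[(i)] If the neck pinch is nondegenerate, then as $t\nearrow T$
\[
\sup_{L_t\cap B}|H|\sim\cos\tfrac\phi2\;\frac{\alpha_0(t)}{\sqrt{T-t}},\qquad
\sup_{L_t\cap B}|A|\sim\frac{\cos\frac\phi2}{\sin^2\frac\phi2}\;\frac1{\alpha_0(t)\sqrt{T-t}},
\]
where
\[
\alpha_0(t)=2e^{-(1+\gamma)/2}\exp\Big(-\sqrt{\tfrac12|\log(T-t)|}\Big).
\]
\item[(ii)] If the neck pinch is degenerate, then $|H|$ is bounded on $L_t\cap B$ uniformly in $t<T$, and $\liminf_{t\nearrow T}(T-t)\sup_{L_t\cap B}|A|>0$.
\end{enumerate}
\end{theorem}

The second case does occur.

\begin{theorem}\label{thm:examples}
In each of the following classes there is a mean curvature flow of closed embedded Lagrangian surfaces $(L_t)_{t\in[0,T)}$, with $T<\infty$, whose only singularity at time $T$ is a neck pinch and which satisfies $\sup_{t<T}\sup_{L_t}|H|<\infty$:
\begin{enumerate}
\item[(a)] graded, rational surfaces of genus two in the flat torus $\C^2/\Z[i]^2$, whose Lagrangian angle has arbitrarily small oscillation;
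\item[(b)] tori in $\C^2$.
\end{enumerate}
\end{theorem}

\begin{remark}
By (a), nondegeneracy cannot be dropped from the theorem of \cite{LO}. By (b), the theorem of Li--Wang fails for embedded surfaces in $\R^4$.
\end{remark}

\begin{remark}
In Theorem \ref{thm:main}(i) the neck has size $\sim\alpha_0(t)\sqrt{T-t}$, and the suprema are attained at a comparable distance from $x_0$. So \eqref{eq:LO} fails for $r=\frac12$. No constant in the asymptotics depends on the initial data. A law of the same shape is known for the planar Keller--Segel system \cite{HV,CGMN} and Stefan problem \cite{HR}. Our proof does not use the matched asymptotics or the spectral theory of those papers.
\end{remark}

\begin{remark}
We do not determine the exact size of the neck at a degenerate neck pinch, and we make no claim about singularities which are not neck pinches.
\end{remark}

\subsection{Organization}

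Section \ref{sec:prelim} recalls the structure of the flow near a neck pinch and defines the flux of $\nabla\theta$ through the neck, where $\theta$ is the Lagrangian angle. Section \ref{sec:laplacian} bounds $\Delta\theta=\partial_t\theta$ in terms of $\sup|H|^2$, losing only a small multiple of a logarithm. In Section \ref{sec:flux} we deduce that once $H$ is large, the flux is almost constant during the time in which the neck changes its size. The neck must then close quickly (Proposition \ref{prop:runaway}). Section \ref{sec:grading} shows that such a neck pinch is nondegenerate and computes its rate. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}. In Section \ref{sec:examples} we obtain Theorem \ref{thm:examples} from the borderline member of a family in which some flows pinch and others do not.

\section{Preliminaries}\label{sec:prelim}

Flows are parametrized normally, so that $H=J\nabla\theta$, $\partial_t\theta=\Delta\theta$ and $\partial_tg=-2\langle H,A\rangle$.

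\subsection{Lawlor necks}\label{ss:lawlor}

The oriented Lagrangian planes in $\C^2$ with Lagrangian angle $\vartheta$ are the complex lines of an orthogonal complex structure $I_\vartheta$. Let $V=P_1\cup P_2$ be a transverse pair of planes with Lagrangian angle $0$, meeting at the angle $\phi$. There are $I_0$-linear coordinates in which $P_1=\{z_2=0\}$, $P_2=\{z_1=0\}$ and
\begin{equation}\label{eq:coords}
|x|^2=|z_1|^2+|z_2|^2+2\cos\phi\,\re(z_1\bar z_2),\qquad \omega-i\im\Omega=\sin\phi\;dz_1\wedge dz_2 .
\end{equation}
Up to translation and dilation, the exact Lawlor necks asymptotic to $V$ are $\{z_1z_2=\pm1\}$. Exchanging the labels of the planes exchanges the two necks. We put
\[
N=\{z_1z_2=1\}.
\]
This is the connected sum $P_1\#P_2$ in the convention of \cite[\S2.2]{Sz}. For $\phi=\frac\pi2$ it is generated by a hyperbola in the first quadrant (see \S\ref{ss:data}), and the general case follows by continuity in $\phi$.

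If $z_1=e^{u+iw}$, the metric of $N$ is $2\lambda(du^2+dw^2)$ with $\lambda=\cosh2u-\cos\phi\cos2w$, and $|A|^2=2\lambda^{-3}\sin^2\phi$. Hence
\begin{equation}\label{eq:N}
\kappa:=\max_N\big|\nabla\log|z_1|\big|=\frac1{2\sin\frac\phi2},\qquad \max_N|A|=\frac{\cos\frac\phi2}{\sin^2\frac\phi2}.
\end{equation}

\subsection{Neck pinches}

A singular point $(x_0,T)$ is a \emph{neck pinch} if one tangent flow there is a multiplicity one transverse pair of planes $V$ with equal Lagrangian angles. We rotate $\Omega$ so that this angle is $0$. For rationality we refer to \cite[Definition 7]{Sz}; it enters only through the results that we quote.

Let $\tau=-\log(T-t)$ and $M_\tau=e^{\tau/2}(L_t-x_0)$. Write $\underline\theta_\tau$ and $\|\cdot\|_\tau$ for the mean of $\theta$ and the $L^2$ norm on $M_\tau$ with the weight $e^{-|x|^2/4}$.

\begin{definition}[{\cite[Definition 19]{Sz}}]\label{def:nondeg}
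Label the planes so that $L_t$ is the connected sum $P_1\#P_2$ near $x_0$ for $t$ close to $T$. The neck pinch is \emph{nondegenerate} if, for $\tau_i\to\infty$, the functions $(\theta-\underline\theta_{\tau_i})/\|\theta-\underline\theta_{\tau_i}\|_{\tau_i}$ on $M_{\tau_i+\tau}$, $\tau\in(0,2]$, converge to $-(8\pi)^{-1/2}$ on $P_1$ and to $(8\pi)^{-1/2}$ on $P_2$. Otherwise it is \emph{degenerate}.
\end{definition}

Our estimates are local and use only the following structure. Let the ambient space be $\C^2$, or a fixed compact $X$ dilated by a factor at least $\delta^{-1}$. We identify its unit ball about $x_0$ with $B_1\subset\C^2$ by normal coordinates.

\begin{definition}\label{def:neck}
A Lagrangian mean curvature flow $(L_t)_{t\in[-1,T)}$ in $B_1$ is a \emph{$\delta$-neck} if it has a grading with $|\theta|\leq\delta$, and for each $t$ there are $p(t)\in B_\delta$ and $a(t)\in(0,\delta^2)$ such that $a(t)^{-1}(L_t-p(t))$ is
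\begin{itemize}
\item inside $B_{2/\delta}$, a graph over $N$ with $C^1$ norm at most $\delta$;
\item outside $B_{1/\delta}$, the graph over $V$ of a map $f$ with $|f|/|x|+|Df|\leq\delta$.
\end{itemize}
\end{definition}

\begin{theorem}[{\cite[Theorems 8.2 and 8.3]{LSS}}]\label{thm:LSS}
In the setting of Theorem \ref{thm:main}, label the planes as in Definition \ref{def:nondeg}. There are $p(t)$ and $a(t)$, with $|p(t)-x_0|+a(t)=o(\sqrt{T-t})$, which have the following property. For every $\delta>0$ there is $\rho>0$ such that the flow in $B_\rho(x_0)\times[T-2\rho^2,T)$ becomes a $\delta$-neck after dilation by $\rho^{-1}$ and a translation in time.
\end{theorem}

The passage from $\C^2$ to compact $X$ is in the last section of \cite{LSS}. The bound on $p$ and $a$ expresses that the tangent flow is $V$. The bound on $\theta$ follows from the $C^1$ closeness to special Lagrangians.

For a $\delta$-neck we set
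\[
r=|x-p(t)|+a(t),\qquad h(t)=\sup_{L_t\cap B_{1/2}}|H|,\qquad v=\Delta\theta=\partial_t\theta,\qquad c(t)=\frac1{2\pi}\int_{\Gamma_t}\partial_\nu\theta .
\]
Here $\Gamma_t\subset L_t$ is the loop lying over $\{|z_1|=1\}\subset N$, and the conormal $\nu$ points towards the $P_1$ end. We call $c$ the \emph{flux}. Until the end of Section \ref{sec:flux}, $\delta$ is small, constants $C$ depend only on $V$ and $X$, and $o(1)$ tends to zero with $\delta$. We write $f\asymp g$ if $C^{-1}\leq f/g\leq C$.

\subsection{Compactness}

Take a sequence of $\delta_i$-necks with $\delta_i\to0$, and magnify them parabolically about points $(x_i,t_i)\in B_{3/4}\times[-\frac12,T_i)$. By Definition \ref{def:neck}, a subsequence of the slices at time $t_i$ converges to the empty set, a plane, a translate of $V$, or a translate of a dilate of $N$.

\begin{lemma}\label{lem:compact}
At times $t\leq t_i$ the magnified flows converge to the static flow on this limit, smoothly except at the vertex of $V$. Consequently, around each point of a $\delta$-neck in $B_{3/4}\times[-\frac12,T)$, the flow is a graph with uniform scale-invariant bounds on a backward parabolic ball of radius $r/C$, and
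\begin{equation}\label{eq:basic}
|\nabla^kA|\leq C_kr^{-1-k},\qquad|\nabla^k\theta|\leq C_k\delta r^{-k}.
\end{equation}
\end{lemma}

\begin{proof}
The area ratios are bounded. For a cutoff function $\chi$ we have
\[
\frac d{dt}\int\theta^2\chi^2\leq-\int|H|^2\chi^2+C\int\theta^2|D\chi|^2 ,
\]
so $H\to0$ locally in $L^2$ of spacetime. Hence $\frac d{dt}\int\chi^2=\int(2\chi\, D\chi\cdot H-\chi^2|H|^2)$ tends to zero in $L^1(dt)$, and all time slices have the same limit as measures. White's regularity theorem \cite{White} gives smooth convergence wherever this limit is smooth. The uniform bounds follow by magnifying by $r^{-1}$, together with interior estimates for $\partial_t\theta=\Delta\theta$.
\end{proof}

\begin{lemma}\label{lem:twotimes}
There is $\sigma\in(0,1)$ such that if $h\leq Q$ between the times $t$ and $t'$, and $Q|t-t'|\leq\sigma a(t)$, then $\frac12a(t)\leq a(t')\leq2a(t)$ and $|p(t')-p(t)|\leq a(t)$.
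\end{lemma}

\begin{proof}
Points move by at most $\sigma a(t)$. So if $\sigma,\delta\to0$, then $a(t)^{-1}(L_{t'}-p(t))$ converges to $N$. This forces $a(t')/a(t)\to1$ and $|p(t')-p(t)|/a(t)\to0$.
\end{proof}

\subsection{Coordinates on the two sheets}\label{ss:sheets}

Let $|q-p(t)|\leq Ca(t)$ and $|\vartheta|\leq\delta$. We call $z_1,z_2$ \emph{adapted to $(q,\vartheta)$} if they are affine functions vanishing at $q$, whose linear parts are $I_\vartheta$-linear at $q$ and within $C\delta$ of those in \eqref{eq:coords}. Fix a large constant $K$. The part of the $P_j$ end of $L_t$ where $|z_j|\geq Ka(t)$ is a sheet $S_j$, on which $z_j$ is a coordinate and $|z_j|\asymp r$.

In this coordinate $\Delta=(\det g)^{-1/2}\dv(G\,D\,\cdot)$. The matrix $G$ is a smooth function of the point and the tangent plane. It equals the identity when $x=q$ and $\theta=\vartheta$, because $z_j$ is conformal on a complex line. Since $d\theta\neq0$ on the Lagrangian Grassmannian and $|A|\leq C/r$, we get
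\begin{equation}\label{eq:G}
|G-\mathrm{Id}|\leq C\mu,\qquad|DG|\leq C(|H|+\mu/r),\qquad\mu:=|\theta-\vartheta|+|x-q| .
\end{equation}

Let $\bar\theta_j(\rho,t)$ be the mean of $\theta$ over the circle $\{|z_j|=\rho\}$ in $S_j$, and let $m=\bar\theta_1-\bar\theta_2$. By the divergence theorem, the outward flux of $\nabla\theta$ through this circle is $\pm2\pi c+O(\rho^2\sup|v|)$. Here and below the upper sign refers to $j=1$. By \eqref{eq:G},
\begin{equation}\label{eq:radial}
\rho\,\partial_\rho\bar\theta_j=\pm c+O\big(\rho^2\sup|v|+\rho\sup\mu|H|\big),
\end{equation}
where the suprema are over $\{r\leq C\rho\}$. These estimates remain valid after magnifying the flow.

\section{Laplacian estimate}\label{sec:laplacian}

In this section and the next we consider a $\delta$-neck, a time $t_0\geq0$ and a number $Q$ such that
\begin{equation}\label{eq:H}\tag{H}
Q\geq\delta^{-1},\qquad h\leq Q\ \text{ on }[t_0-Q^{-2},t_0],\qquad h(t_0)\geq Q/2 .
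\end{equation}
Since $|H|\leq C\delta/r$, this implies $Qa(t_0)\leq C\delta$.

In the proofs we \emph{normalize}, translating and magnifying so that $t_0=0$, $p(t_0)=0$ and $Q=1$. Then $|H|\leq1$ on a large ball for $t\in[-1,0]$. Lemma \ref{lem:compact} shows that $|p(t)|+a(t)=o(1)$ at these times. Interior estimates for the equation satisfied by $\nabla\theta$ give
\begin{equation}\label{eq:higher}
|\nabla^k\theta|\leq C_kr^{1-k}\qquad\text{for }k\geq1,\ r\leq1,\ t\in[-\tfrac12,0].
\end{equation}
In particular $|v|\leq C/r$. The goal of this section is a much better bound, in which it is essential that $\eta$ can be small.

\begin{proposition}\label{prop:laplacian}
For each $\eta>0$ there is $C_\eta$ such that, if \eqref{eq:H} holds and $\delta$ is small enough depending on $\eta$, then
\[
|v|\leq Q^2\Big(\eta\log\frac1{Qr}+C_\eta\Big)\qquad\text{for }r\leq\frac1{8Q},\quad t\in[t_0-\tfrac14Q^{-2},t_0].
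\]
\end{proposition}

\begin{proof}
Normalize. Differentiating $v\,d\mathrm{vol}=\partial_i(\sqrt{\det g}\,g^{ij}\partial_j\theta)\,dx$ in time gives
\begin{equation}\label{eq:v}
(\partial_t-\Delta)v=|H|^2v+\dv Z,\qquad Z=\big(2\langle H,A\rangle-|H|^2g\big)\nabla\theta ,
\end{equation}
and $|Z|\leq C|A|$. The surface $L_t\cap B_2$ is an annulus whose boundary has bounded length and geodesic curvature. The Gauss equation and Gauss--Bonnet therefore give
\begin{equation}\label{eq:GB}
\int_{L_t\cap B_2}|A|^2\leq C .
\end{equation}

Let $\chi$ be a cutoff function which is supported in $B_2$ and equals $1$ on $B_1$. On the support of $D\chi$, the quantities $A$, $v$ and $\nabla v$ are bounded by \eqref{eq:basic}. Integrating by parts,
\[
\frac d{dt}\int|\nabla\theta|^2\chi^2\leq-\int v^2\chi^2+C\int_{L_t\cap B_2}(1+|A|).
\]
So there is $t_*\in[-\frac34,-\frac12]$ at which $\int v^2\chi^2\leq C$.

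Fix $t_1\in[-\frac14,0]$ and $y\in L_{t_1}$ with $r_1:=r(y,t_1)\leq\frac18$. Embed $X$ isometrically in a Euclidean space, and put
\[
s=t_1+r_1^2-t,\qquad k=\frac{e^{-|x-y|^2/4s}}{4\pi s},\qquad Y(t)=\int_{L_t}v^2\chi^2k .
\]
Then $Y(t_*)\leq C$. Huisken's monotonicity formula \cite{Huisken}, with the bounded forcing term coming from the embedding, gives $Y'\leq CY+\int k\,(\partial_t-\Delta)(v^2\chi^2)$. We insert \eqref{eq:v} and integrate the divergence by parts. All terms containing derivatives of $\chi$ are bounded, so
\[
Y'\leq CY+C+\int\chi^2\big(-2|\nabla v|^2k+2|\nabla v||Z|k+2|v||Z||\nabla k|\big).
\]
By \eqref{eq:GB} we have $\int\chi^2|Z|^2k\leq C/s$. Cauchy--Schwarz now gives
\begin{equation}\label{eq:Y}
Y'\leq CY+\frac Cs+\frac{CE}{s}\,Y^{1/2},\qquad E^2:=\int_{L_t}\chi^2|A|^2\,\frac{|x-y|^2}s\,e^{-|x-y|^2/4s}.
\end{equation}

We always have $E\leq C$. We claim that $E\leq\eta$ if $s/r_1^2$ is large and $\delta$ is small, both depending only on $\eta$. Take a sequence with $\delta\to0$ and $s/r_1^2\to\infty$, and magnify by $s^{-1/2}$ about $(y,t_1)$. The slices at time $t_1$ converge to $V$ with its vertex at the origin. By Lemma \ref{lem:compact} the slices at time $t$ do too, smoothly away from the origin. The weight in $E$ vanishes at the origin and at infinity, so \eqref{eq:GB} gives $E\to0$, as claimed.

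By \eqref{eq:Y}, the function $W=(\eta^{-2}+Y)^{1/2}$ satisfies $W'\leq CW+C(\eta+E)/s$. Integrating from $t_*$,
\[
Y^{1/2}\leq C\eta\log(1/r_1)+C_\eta\qquad\text{on }[t_*,t_1].
\]
On the backward parabolic ball of radius $r_1/C$ about $(y,t_1)$ we have $k\geq(Cr_1^2)^{-1}$, and $|\dv Z|\leq Cr_1^{-2}$ by \eqref{eq:basic} and \eqref{eq:higher}. The local supremum estimate for \eqref{eq:v} gives $|v(y,t_1)|\leq C\sup Y^{1/2}+C$. Replacing $\eta$ by $\eta/C$ completes the proof.
\end{proof}

\section{Flux estimate}\label{sec:flux}

We now show that under \eqref{eq:H} the flux determines both the mean curvature and the motion of the neck, and that it changes slowly. We start with an estimate for the flat Laplacian $\Delta_0$.

\begin{lemma}\label{lem:cauchy}
Let $u$ be a real function on $\{\rho_0\leq|z|\leq\rho_1\}\subset\C$, where $\rho_1\leq1$, with $|Du|\leq1$ and $|\Delta_0u|\leq|z|^{-1/2}$. There is a constant covector $\xi$ such that, for $2\rho_0\leq|z|\leq\rho_1/2$,
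\[
|Du|\leq C\Big(\max_{|z|=\rho_1}|Du|+\frac{\rho_0}{|z|}+\rho_1^{1/2}\Big),\qquad
|Du-\xi|\leq C\Big(\frac{\rho_0}{|z|}+\frac{|z|}{\rho_1}+|z|^{1/2}\Big).
\]
\end{lemma}

\begin{proof}
Apply the Cauchy--Pompeiu formula to $\partial_zu$. The inner boundary contributes $O(\rho_0/|z|)$. The outer boundary contributes $O(\max_{|z|=\rho_1}|Du|)$, and this term differs from its value at $z=0$ by $O(|z|/\rho_1)$. The area term is $O(\rho_1^{1/2})$. It differs from its value at $z=0$ by at most $C|z|\int_{\C}|\zeta|^{-3/2}|\zeta-z|^{-1}=C|z|^{1/2}$.
\end{proof}

\begin{proposition}\label{prop:flux}
Assume \eqref{eq:H}. Then $|c(t_0)|\asymp Qa(t_0)$, and the following hold for all $t\in[t_0-\sigma a(t_0)/Q,\,t_0]$.
\begin{enumerate}
\item[(i)] $h(t)=\kappa|c(t)|/a(t)+o(Q)$. On compact subsets of $a(t)^{-1}(L_t-p(t))$, viewed as graphs over $N$, we have $\theta=\mathrm{const}+c(t)\log|z_1|+o(Qa(t))$.
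\item[(ii)] $|(x-p(t))^\perp|\leq Cr\big((a(t)/r)^{1/2}+(Qr)^{1/2}\big)$.
\item[(iii)] $c(t)=(1+o(1))\,c(t_0)$.
\item[(iv)] $a(t)^2=a(t_0)^2-(t_0-t)\,c(t_0)/\sin\phi+o(a(t_0)^2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Normalize, and write $a=a(0)\leq C\delta$ and $\Lambda=\log(1/a)$. For $t\in[-\sigma a,0]$, Lemma \ref{lem:twotimes} gives $a(t)\asymp a$ and $|p(t)|\leq a$. By Proposition \ref{prop:laplacian},
\begin{equation}\label{eq:vsmall}
|v|\leq C\log(1/r)\quad\text{and}\quad|v|=o(\Lambda)\qquad\text{for }r\leq\tfrac18 .
\end{equation}

(i) Use coordinates adapted to $(p(t),\vartheta)$, where $\vartheta$ is the value of $\theta$ at a point of $\Gamma_t$. Since $|\nabla\theta|\leq1$, we have $\mu\leq Cr$. By \eqref{eq:G}, \eqref{eq:higher} and \eqref{eq:vsmall}, $|\Delta_0\theta|\leq C\log(1/r)$ on each sheet, for $r\leq\frac18$. Apply the first estimate of Lemma \ref{lem:cauchy} to $\theta/C$ with $\rho_0=Ka(t)$ and $\rho_1=\delta^{1/2}$. Together with $|H|\leq1$ and $|H|\leq C\delta/r$, this gives
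\begin{equation}\label{eq:Hdecay}
|H|\leq C(\delta^{1/4}+a/r)
\end{equation}
on the whole region over which $h(t)$ is taken.

Now let $\delta\to0$ along a sequence. By \eqref{eq:higher}, the functions $(\theta-\vartheta)/a(t)$ on $a(t)^{-1}(L_t-p(t))$ subconverge smoothly to a function on $N$. The limit is harmonic because $a|v|\to0$, and its gradient is $O(1/|x|)$ by \eqref{eq:Hdecay}. So it is a harmonic function with bounded gradient on the flat cylinder with coordinate $\log z_1$. It therefore equals $c_\infty\log|z_1|$ plus a constant, and comparing fluxes gives $c_\infty=\lim c(t)/a(t)$. With \eqref{eq:N} and \eqref{eq:Hdecay} this proves (i). As $\frac12\leq h(0)\leq1$, we also get $|c(0)|\asymp a$.

(ii) Keep the same coordinates and write $S_1$ as a graph $z_2=f(z_1)$. We have $|\Delta f|\leq C(|H|+1)$ and $|D^2f|\leq C/r$, so $|\Delta_0f|\leq C$ by \eqref{eq:G}. The second estimate of Lemma \ref{lem:cauchy}, with $\rho_1$ a fixed constant, gives a real linear map $\xi$ with $|Df-\xi|\leq C(a/r+r^{1/2})$ for $r\leq1/C$. Integrating from the neck,
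\[
|f-Df\cdot z_1|\leq C\big(a+a\log(Cr/a)+r^{3/2}\big).
\]
The left side controls $|(x-p(t))^\perp|$. The sheet $S_2$ is treated in the same way, and (ii) is trivial where $r\leq Ca$ or $r\geq1/C$.

(iii) Now use, for all $t\in[-\sigma a,0]$, the coordinates chosen above for $t=0$. Along a trajectory starting on $\Gamma_0$, the angle changes by at most $a\sup|v|\leq a\Lambda$. So $\mu\leq C\Lambda r$. Integrating \eqref{eq:radial} from $Ka$, where $m=O(a)$, up to $\rho=a^{3/4}$ gives
\[
m(\rho,t)=2c(t)\log(\rho/a)+O(a+\Lambda\rho^2)=\tfrac12\Lambda\,c(t)+O(a).
\]
At a fixed value of $z_j$, the time derivative of $\theta$ is $v+O(|H|^2)=o(\Lambda)$. Hence $m(\rho,t)-m(\rho,0)=o(\Lambda a)$. It follows that $c(t)-c(0)=o(a)$, which is (iii).

(iv) Let $\Gamma'_t$ be the loop obtained by moving $\Gamma_0$ with the flow. It stays in $\{r\leq Ca\}$, and its length is $O(a)$ because $|\partial_tg|\leq C/a$. Let $\Pi(t)$ be the integral over $\Gamma_t'$ of a primitive of $\im\Omega$, with the loop oriented positively in the $z_1$-plane. By \eqref{eq:coords} and Definition \ref{def:neck},
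\[
\Pi(t)=2\pi\sin\phi\;a(t)^2+o(a^2).
\]
Along $L_t$ we have $\iota_H\Omega=ie^{i\theta}{*d\theta}$, so
\[
\Pi'(t)=\int_{\Gamma'_t}\cos\theta\,{*d\theta}=2\pi c(t)+O\big(\delta a+a^2\sup|v|\big)=2\pi c(0)+o(a).
\]
Integrating in time gives (iv).
\end{proof}

Iterating this proposition shows that large mean curvature forces the neck to close.

\begin{proposition}\label{prop:runaway}
There is $\delta_0>0$ with the following property. Let $(L_t)_{t\in[-1,T)}$ be a $\delta$-neck with $\delta\leq\delta_0$. Suppose that $t_1\geq0$ and $Q_1:=h(t_1)\geq\delta^{-1}$, and that $h\leq Q_1$ on $[t_1-Q_1^{-2},t_1]$. Then
\[
T-t_1\leq Q_1^{-2}.
\]
Moreover, at every $t_0\in[t_1,T)$ we have $c(t_0)<0$, and \eqref{eq:H} holds with $Q=Q(t_0):=\sup_{[t_1-Q_1^{-2},t_0]}h$.
\end{proposition}

\begin{proof}
Call $t\geq t_1$ \emph{good} if $h(t)\geq Q(t)/2$. At a good time \eqref{eq:H} holds. We call the passage from $t$ to $t-d(t)$ a \emph{step}, where
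\[
d(t)=\sigma a(t)/Q(t)\asymp a(t)^2/|c(t)| .
\]
By Proposition \ref{prop:flux}, throughout a step $c$ changes by a factor $1+o(1)$ and $h=(\kappa+o(1))|c|/a$. There is also a constant $q>0$ such that the step multiplies $a^2$ by at most $1-q$ if $c>0$, and by at least $1+q$ if $c<0$.

The time $t_1$ is good. If $c(t_1)>0$, then $h(t_1-d(t_1))>h(t_1)$. This contradicts the hypothesis, since $d(t_1)\leq C\delta Q_1^{-2}$. So $c(t_1)<0$.

Suppose that all times in $[t_1,t]$ are good. On this interval $d$ is bounded below, so $c$ has constant sign and is negative. Take successive steps from $t$ until we pass $t_1$. Each complete step decreases $h$ and multiplies $a^2/|c|$ by at least $1+q/2$. A part of a step multiplies $h$ by at most $1+o(1)$. Hence $Q(t)\leq(1+o(1))h(t)$, and by continuity of $h$ the times slightly after $t$ are good. Being good is a closed condition, so all times in $[t_1,T)$ are good.

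Finally, the lengths of the steps are dominated by a geometric series. Thus
\begin{equation}\label{eq:lifespan}
T-t\leq Ca(t)^2/|c(t)|\qquad\text{for all }t\in[t_1,T).
\end{equation}
At $t=t_1$ the right side is at most $Ca(t_1)/Q_1\leq C\delta Q_1^{-2}$.
\end{proof}

\section{Grading difference estimate}\label{sec:grading}

Throughout this section we are in the setting of Theorem \ref{thm:main}, and \emph{we assume that $H$ is unbounded near $(x_0,T)$}. We take $x_0=0$ in normal coordinates and fix a small ball $B=B_{R_0}$.

For each $\delta$, apply Proposition \ref{prop:runaway} to the $\delta$-neck of Theorem \ref{thm:LSS} at the first time when $h$ reaches a sufficiently large value. We see that Propositions \ref{prop:laplacian} and \ref{prop:flux} hold at all times close to $T$, with $Q\asymp h$, and that $h\to\infty$. The symbol $o(1)$ now refers to the limit $t\nearrow T$. Put
\[
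R=\sqrt{T-t},\qquad\alpha=a/R,\qquad\ell=\log(1/\alpha^2).
\]

\begin{lemma}\label{lem:slow}
We have $\alpha\to0$, $|p|\leq Ca$, and
\begin{equation}\label{eq:slow}
c\sim-\alpha^2\sin\phi,\qquad h\sim\cos\tfrac\phi2\;\alpha/R .
\end{equation}
Moreover $\alpha(t')/\alpha(t)\to1$ when $(T-t')/(T-t)$ stays in a compact subset of $(0,\infty)$. In particular, for each $\eta>0$ we have $\alpha\geq R^\eta$ near $T$.
\end{lemma}

\begin{proof}
Theorem \ref{thm:LSS} gives $\alpha\to0$. Take steps back to $t$ from a time very close to $T$. By Lemma \ref{lem:twotimes} each step moves $p$ by at most $a$, and $a$ grows geometrically, so $|p(t)|\leq Ca(t)$. Since $a\to0$ at $T$, there are many complete steps, and the last one has length $\asymp a(t)^2/|c(t)|$. With \eqref{eq:lifespan} this gives $T-t\asymp a^2/|c|\asymp d(t)$.

Fix $\lambda\in(0,1)$. If $\lambda(T-t)\leq T-t'\leq T-t$, then a bounded number of steps leads from $t'$ past $t$. By Proposition \ref{prop:flux}, $c(t')\sim c(t)$ and
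\[
a(t)^2-a(t')^2=(t'-t)|c(t)|/\sin\phi+o(a(t)^2).
\]
For $T-t'=\lambda(T-t)$ we also have $a(t')^2\leq C\lambda a(t)^2$, with $C$ independent of $\lambda$. Letting $\lambda\to0$ gives $a^2\sim|c|R^2/\sin\phi$. The remaining claims follow, using $\kappa\sin\phi=\cos\frac\phi2$.
\end{proof}

From now on $z_1,z_2$ are the coordinates \eqref{eq:coords}, which are adapted to $(0,0)$. Let $D(R)$ be the oscillation of $\theta$ on $\{|x|\leq R,\ T-R^2\leq t<T\}$. Since $\theta\to0$ at $(0,T)$, we have $|\theta|\leq D(R)$ on this set.

\begin{lemma}\label{lem:dominance}
We have $D(R)\sim|c|\ell$, and on $L_t\cap B$
\begin{equation}\label{eq:growth}
|\theta|\leq CD(R)(1+|x|/R)^{1/2}.
\end{equation}
For any $R_i\to0$, the functions $\theta/D(R_i)$ on the flows $R_i^{-1}L_{T+R_i^2t}$, $t<0$, subconverge smoothly away from the origin to constants $\beta_j$ on $P_j$, with $\beta_2-\beta_1=1$. Finally, for $Ka\leq\rho\leq R$,
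\begin{equation}\label{eq:match}
m(\rho,t)=c\big(2\log(\rho/a)+o(1)\big)+O(\alpha^2\rho/R)+o(\ell)\,\alpha^2\rho^2/R^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\tilde D(R)=\sup_{R\leq R'\leq R_0}D(R')(R/R')^{1/2}$. On the rescaled flows, the functions $u_i=\theta/\tilde D(R_i)$ satisfy $|u_i|\leq\max\{1,|x|,|t|^{1/2}\}^{1/2}$. They subconverge away from the origin to a solution of the heat equation on each punctured plane. The limit is locally bounded, so it extends across the origin. It is ancient and grows sublinearly, so it equals a constant $\beta_j$ on $P_j$.

The functions $(u_i-\max\beta_j)_+$ and $(\min\beta_j-u_i)_+$ are subsolutions of the heat equation. By dominated convergence, their Gaussian integrals at any fixed negative time tend to zero. By Huisken's formula, cut off near $\partial B$, they tend to zero uniformly on bounded sets at all later times. Hence $D(\lambda R_i)/\tilde D(R_i)\to|\beta_1-\beta_2|$ for every $\lambda>0$. This shows that
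\begin{equation}\label{eq:Dslow}
D(\lambda R)=D(R)+o(\tilde D(R)).
\end{equation}

We claim that $\tilde D\sim D$. Proposition \ref{prop:flux}(i) and Lemma \ref{lem:slow} give $D(R)\geq|c|/C\geq R^{1/4}$. So if $R'$ attains the supremum in $\tilde D(R)$ up to a factor $1+o(1)$, then $R'\to0$ and $\tilde D(R')\sim D(R')$. By \eqref{eq:Dslow}, $D(R'/2)\sim D(R')$. If $R'\geq2R$, then $R'/2$ would give a larger value by a factor close to $\sqrt2$. Thus $R'\leq2R$, and $D(R)\geq D(R'/2)\geq(1-o(1))\tilde D(R)$. This proves the claim, and with it \eqref{eq:growth} and $|\beta_1-\beta_2|=1$.

It follows that $D(R)\sim|m(R,t)|\leq CRh\leq C\alpha$. So on $\{r\leq CR\}$ we have $\mu\leq C\alpha$ and $|H|\leq C\alpha/R$, and Proposition \ref{prop:laplacian} gives
\begin{equation}\label{eq:vTypeI}
|v|\leq o(\ell)\,\alpha^2/R^2 .
\end{equation}
By Proposition \ref{prop:flux}(i), there is a constant $\theta_*$ such that $\theta=\theta_*\pm c\log(|z_j-z_j(p)|/a)+o(|c|)$ on the circle $\{|z_j|=Ka\}$ in $S_j$. As $K$ is large, the mean value property of the logarithm gives $m(Ka,t)=c(2\log K+o(1))$. Integrating \eqref{eq:radial} yields \eqref{eq:match}. At $\rho=R$ it reads $m(R,t)\sim c\ell<0$. Hence $D(R)\sim|c|\ell$ and $\beta_1<\beta_2$.
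\end{proof}

We can now find the size of the neck, by following the difference of the gradings on the two sheets.

\begin{proposition}\label{prop:rate}
We have $\alpha\sim\alpha_0$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:slow} there is a smooth function $\rho_*(\tau)\asymp\alpha^{1/2}R$ with $|d\log\rho_*/d\tau|\leq1$. Let $\Sigma_j=S_j\cap\{\rho_*\leq|z_j|\leq R_0/2\}$, and put
\[
k=\frac{e^{-|x|^2/4R^2}}{4\pi R^2},\qquad g_j=\log\frac{|z_j|}R-\frac{\ell_0}2,\qquad\ell_0=\log4-\gamma .
\]
The constant $\ell_0$ is chosen so that $\int_{P_j}g_jk=0$. Define
\[
b_j=\int_{\Sigma_j}\theta k,\qquad\hat b_j=\int_{\Sigma_j}\theta g_jk,\qquad b=b_2-b_1,\qquad\hat b=\hat b_2-\hat b_1 .
\]
Lemma \ref{lem:dominance} and dominated convergence give
\begin{equation}\label{eq:bsize}
b\sim D(R)\sim\sin\phi\;\ell e^{-\ell},\qquad\hat b=o(b).
\end{equation}

We differentiate these integrals with respect to $\tau$, using $d/d\tau=R^2\,d/dt$. Call a term \emph{negligible} if it is $O(|c|\alpha^{1/3})$. Let $\square^*=\partial_t+\Delta-|H|^2$. For $\psi=k$ and $\psi=g_jk$, Green's formula gives
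\begin{equation}\label{eq:green}
\frac d{d\tau}\int_{\Sigma_j}\theta\psi=R^2\int_{\Sigma_j}\theta\,\square^*\psi+R^2\int_{|z_j|=\rho_*}(\theta\,\partial_\nu\psi-\psi\,\partial_\nu\theta)+\text{negligible},
\end{equation}
where $\nu$ points into $\Sigma_j$. Indeed, the outer boundary contributes $O(e^{-1/CR^2})$. The inner boundary moves with speed $O(\rho_*/R^2+|H|)$ relative to the flow, which contributes $O(D\ell\alpha)$.

Consider the interior term, and write $\hat r=r/R$. On $\Sigma_j$, by \eqref{eq:slow}, \eqref{eq:growth} and Proposition \ref{prop:flux}(ii),
\[
R|H|\leq C\alpha,\qquad\mu\leq C\alpha(1+\hat r),\qquad|x^\perp|/r\leq C\alpha^{1/2}(\hat r^{-1/2}+\hat r^{1/2}).
\]
We have $\partial_tg_j=\frac1{2R^2}+O(|H|/r)$ and $Dg_j(x)=1$. By \eqref{eq:G}, $\Delta g_j=O(|H|/r+\mu/r^2)$. Hence
\begin{align*}
R^2\,\square^*k&=-\Big|RH+\frac{x^\perp}{2R}\Big|^2k+O(|x|^2)k,\\
R^2\,\square^*(g_jk)&=g_jR^2\,\square^*k-\frac k2+O\Big(\frac{R|H|}{\hat r}+\frac\mu{\hat r^2}+\frac{|x^\perp|}r\Big)k ,
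\end{align*}
where the term $O(|x|^2)$ comes from the curvature of $X$. Multiply by $\theta$, use \eqref{eq:growth}, and integrate over $\Sigma_j$, where $\hat r\geq\alpha^{1/2}/C$. The interior term in \eqref{eq:green} is then $O(D\alpha^{1/2})$ for $\psi=k$, and $-\frac12b_j+O(D\alpha^{1/2})$ for $\psi=g_jk$. Both errors are negligible.

On the inner boundary we have $4\pi R^2k=1+O(\alpha)$, $R^2\rho_*|\nabla k|\leq C\alpha$ and $\rho_*|\nabla\theta|\leq C\alpha^{3/2}$. By \eqref{eq:vTypeI} and \eqref{eq:G},
\[
\int\partial_\nu\theta=\pm2\pi c+O(\alpha^3\ell),\qquad\int\theta\,\partial_\nu g_j=2\pi\bar\theta_j(\rho_*,t)+O(\alpha D).
\]
So, up to negligible terms,
\[
b_j'=\mp\frac c2,\qquad\hat b_j'=-\frac{b_j}2+\frac12\bar\theta_j(\rho_*,t)\mp\frac c2\Big(\log\frac{\rho_*}R-\frac{\ell_0}2\Big).
\]
By \eqref{eq:match}, $m(\rho_*,t)=c(2\log(\rho_*/a)+o(1))$. When we subtract the equations for the two sheets, $\rho_*$ cancels:
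\[
b'=c\,(1+O(\alpha^{1/3})),\qquad b+2\hat b'=-c\,(\ell+\ell_0+o(1)).
\]

Put $y=-\log b$, so that $y'>0$ and $y\to\infty$. We eliminate $c$, using $\ell\alpha^{1/3}\to0$, and divide by $b$. Since $\hat b'/b=(\hat b/b)'-y'\hat b/b$ and $\hat b=o(b)$, we obtain
\[
1+2(\hat b/b)'=y'\,(\ell+\ell_0+o(1)).
\]
By \eqref{eq:bsize}, $\ell=y+\log y+\log\sin\phi+o(1)$. Integration gives
\[
\tau=\tfrac12y^2+y\log y+(\log\sin\phi+\ell_0-1)y+o(y)=\tfrac12(\ell+\ell_0-1)^2+o(\ell).
\]
Thus $\ell=\sqrt{2\tau}+1+\gamma-\log4+o(1)$, and $\alpha=e^{-\ell/2}\sim\alpha_0$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Suppose that the neck pinch is nondegenerate. Then $H$ is unbounded near $(x_0,T)$ by \cite[Theorem 1.1]{LO}, so Section \ref{sec:grading} applies. The formula for $H$ follows from \eqref{eq:slow} and Proposition \ref{prop:rate}. By Lemma \ref{lem:compact}, $a(t)\sup_{L_t\cap B}|A|\to\max_N|A|$. Together with \eqref{eq:N}, this gives the formula for $A$ and proves (i).

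For (ii), suppose first that $H$ is unbounded near $(x_0,T)$. By Lemma \ref{lem:dominance}, the functions $\theta/D(R_i)$ subconverge to constants with $\beta_2-\beta_1=1$. Their Gaussian means and norms also converge. This follows from \eqref{eq:growth} inside $B$, and outside $B$ from the boundedness of $\theta$ and the bound $D(R)\geq R^{1/4}$. Each plane has Gaussian area $4\pi$, so after subtracting the mean and normalizing we obtain $-(8\pi)^{-1/2}$ on $P_1$ and $(8\pi)^{-1/2}$ on $P_2$. The neck pinch is therefore nondegenerate.

Hence at a degenerate neck pinch we have $|H|\leq Q$ near $x_0$ for some $Q$. If $Q(T-t)\leq\sigma a(t)$ at some late time $t$, then Lemma \ref{lem:twotimes} gives $a(t')\geq a(t)/2$ for all $t'>t$, which is impossible. So
\begin{equation}\label{eq:adeg}
a(t)\leq\sigma^{-1}Q\,(T-t).
\end{equation}
The lower bound for $|A|$ follows. \qed

\section{Proof of Theorem \ref{thm:examples}}\label{sec:examples}

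We look for a flow on the border between pinching and not pinching, as was done for rotationally symmetric hypersurfaces in \cite{AAG}. The circle-invariant initial data and the use of a primitive of the Liouville form follow Neves \cite{Neves}. Necks joining flat tori were studied in \cite{STW}.

\subsection{The initial data}\label{ss:data}

Write the standard coordinates of $\C^2$ as $(x_1+iy_1,x_2+iy_2)$. Take $z_1=x_1+ix_2$ and $z_2=y_1-iy_2$, so that \eqref{eq:coords} holds with $\phi=\frac\pi2$. A curve $\zeta$ in $\C\setminus\{0\}$ generates the Lagrangian $\{\zeta\cdot(\cos w,\sin w)\}$. On it $z_1z_2=\im\zeta^2/2$, and its Lagrangian angle is $\arg(\zeta\zeta')$.

Fix smooth, even, nonnegative, nonzero functions $\psi_0,\psi_1,\psi_2$ supported in $\{|\xi|<1\}$, $\{1<|\xi|<2\}$ and $\{3<|\xi|<4\}$ respectively, with $\psi_0=1$ near $0$. Put
\[
\psi=M\psi_2-\psi_1,\qquad F(t)=\int_0^\infty\psi(\xi)\,e^{-\xi/2t}\,\frac{d\xi}\xi,\qquad F(0)=0 .
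\]
Choose $M$ so large that $F>0$ on $[1,3]$. For small $t>0$ we have $F(t)<0$, so we can fix
\[
0<s_-<-\min_{[0,3]}F<s_+ .
\]
For $s\in[s_-,s_+]$ and small $\eps>0$, consider the curve near the first quadrant given by
\[
\frac{\zeta^2}2=\xi+i\Big(\frac{s\eps}{|\log\eps|}\psi_0(\xi)+\eps\psi(\xi)\Big),\qquad\xi\in\R .
\]
It generates an embedded exact Lagrangian with $|\theta|\leq C\eps$. This Lagrangian agrees with $V$ outside $B_3$, and with $(s\eps/|\log\eps|)^{1/2}N$ near the origin. We close it up in one of two ways, obtaining a surface $L^s_0$.

\begin{enumerate}
\item[(a)] Work in $\C^2/(4\eps^{-1}\Z[i]^2)$, where $P_1$ and $P_2$ become tori meeting only at the origin. The result is a graded surface of genus two with $|\theta|\leq C\eps$. Dilate the ambient torus to $\C^2/\Z[i]^2$. The inclusion of the surface is an isomorphism on $H_1$. So the prequantum connection can be twisted by a flat connection to have trivial holonomy on the surface, which is therefore rational. We undo the dilation for the rest of the proof.
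\item[(b)] Stay in $\C^2$, and join the two ends of $\zeta$ outside $B_{2/\eps}$ by the dilate by $\eps^{-1}$ of a fixed smooth arc in the first quadrant. The result is an embedded torus, which is graded inside $B_{2/\eps}$.
\end{enumerate}

Let $L^s_t$ be the flow and $T^s$ its maximal time of existence. In both cases the flow is invariant under $(z_1,z_2)\mapsto(iz_1,-iz_2)$. Its area ratios are uniformly bounded at scales up to $\eps^{-1}$, by the monotonicity formula. In the next two lemmas, the limits are as $\eps\to0$, uniformly in $s\in[s_-,s_+]$ and $0\leq t<\min\{T^s,3\}$.

\subsection{The size of the neck}

Near $t=0$ we supplement White's theorem by pseudolocality \cite[Theorem 1.5]{INS}: a flow with bounded area ratios which is initially a graph with sufficiently small gradient in a ball remains a graph with small gradient, in a smaller ball, for a definite time.

\begin{lemma}\label{lem:family}
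Fix $\rho_0\in(0,1]$ and $\delta>0$. For small $\eps$, we have $|\theta|\leq C\eps$ in $B_{\eps^{-1/2}}$. Outside $B_{\rho_0/4}$ the flow is embedded and has bounded curvature. The flow in $B_{\rho_0}$ is a $\delta$-neck with $p=0$, after dilation by $\rho_0^{-1}$ and a translation in time.
\end{lemma}

\begin{proof}
By pseudolocality, outside a fixed large ball the flow remains a small graph over its initial surface, with bounded curvature. So $L_t^s\cap B_{1/\eps}$ remains an immersed annulus. It is graded and exact, and $|\theta|\leq1$ on its boundary. The function $|x|^2+4t$ solves the heat equation along the flow, so the maximum principle gives $|\theta|\leq C\eps+\eps^2(|x|^2+4t)$. The argument of Lemma \ref{lem:compact} now shows that the flow converges to the static flow on $V$, smoothly away from the origin. It remains to describe small scales.

Fix a small $\eta>0$. Let $\rho(t)$ be the infimum of those $\rho$ for which $L^s_t\cap(B_2\setminus B_\rho)$ is a graph over $V$ with $|f|/|x|+|Df|\leq\eta$. Then $\rho(t)\to0$ as $\eps\to0$. Also $\rho(t)>0$, since an annulus cannot be disconnected by removing finitely many points.

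Take sequences $\eps_i\to0$, $s_i$, $t_i$ and scales $\rho_i\to0$ with $\rho_i\geq\rho(t_i)$. Since $\theta\to0$, the surfaces $\rho_i^{-1}L^{s_i}_{t_i}$ subconverge, without loss of mass, to an integral cycle calibrated by $\re\Omega$. By King's theorem \cite{King} this is an $I_0$-holomorphic curve. The convergence is $C^1$ near its smooth points of multiplicity one. This follows as in Lemma \ref{lem:compact} if $t_i/\rho_i^2$ is bounded below, and from pseudolocality and the form of the initial data if $t_i/\rho_i^2\to0$.

Outside the unit ball the limit is a graph over $V$. Its $P_1$ end is $z_2=f(z_1)$, where $f$ is holomorphic, $|f|\leq C|z_1|$ and $f(iz_1)=-if(z_1)$. Hence $f=O(1/|z_1|)$, and similarly on the other end. So $z_1z_2$ is bounded on the curve, and therefore constant on each irreducible component. The limit is thus $V$ or $\{z_1z_2=\lambda\}$ with $\lambda\neq0$, with multiplicity one. By exactness $\lambda$ is real.

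If $\rho_i/\rho(t_i)\to\infty$, the limit is a graph over $V$ away from the origin, so it is $V$. If $\rho_i=\rho(t_i)$, the limit cannot be $V$, by the minimality of $\rho(t_i)$. This gives the two conditions of Definition \ref{def:neck}, with one of the necks $\{z_1z_2=\pm1\}$. The sign is locally constant in $t$ and is positive at $t=0$.
\end{proof}

\begin{lemma}\label{lem:action}
We have $\;a(t)^2\log\big(1/a(t)^2\big)=\eps\,\big(s+F(t)+o(1)\big)$.
\end{lemma}

\begin{proof}
Let $u_1$ be a primitive of $\re(z_2\,dz_1)=y\cdot dx$ on $L^s_t\cap B_1$. Put $u_2=u_1-\re(z_1z_2)$, so that $du_2=-\re(z_1\,dz_2)$. Along the flow $\partial_t(y\cdot dx)=d(\theta+y\cdot\partial_tx)$. We may therefore normalize $u_1$ so that, on the sheet $S_j$ and at fixed $z_j$, we have $\partial_tu_j=\theta$.

Let $W(\rho,t)$ be the mean of $u_1$ over $\{|z_1|=\rho\}\subset S_1$ minus the mean of $u_2$ over $\{|z_2|=\rho\}\subset S_2$. Then $\partial_tW=m$, and
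\[
\rho\,\partial_\rho W=\re\frac1{2\pi i}\Big(\int_{|z_1|=\rho}z_2\,dz_1+\int_{|z_2|=\rho}z_1\,dz_2\Big)=(2+o(1))a^2+O(\eps\rho^2).
\]
For the last equality we moved both loops to $\Gamma_t$ by Stokes' theorem, using that $dz_1\wedge dz_2$ restricts to $-i\sin\theta$ times the area form. Since $W(Ka,t)=O(a^2)$, for fixed $\rho\leq\frac12$ we obtain
\[
W(\rho,t)=(1+o(1))\,a^2\log(1/a^2)+O(\eps\rho^2).
\]
At $t=0$ we have $a^2\log(1/a^2)=(1+o(1))s\eps$. Hence
\begin{equation}\label{eq:action}
(1+o(1))\,a(t)^2\log\big(1/a(t)^2\big)=s\eps+\int_0^tm(\rho,t')\,dt'+O(\eps\rho^2)+o(\eps).
\end{equation}

The functions $\theta/\eps$ are bounded in $B_{\eps^{-1/2}}$. They subconverge on each punctured plane to a bounded solution of the heat equation with initial value $\pm\psi'(|x|^2/2)$. Such a solution extends across the origin and is unique; call it $\pm\Theta$. We compute
\[
\Theta(0,t)=\frac1{2t}\int_0^\infty\psi'(\xi)e^{-\xi/2t}d\xi=\frac1{4t^2}\int_0^\infty\psi(\xi)e^{-\xi/2t}d\xi=\frac12F'(t).
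\]
Since $m/\eps\to2\Theta$ on the circle of radius $\rho$, the lemma follows from \eqref{eq:action} by letting first $\eps\to0$ and then $\rho\to0$.
\end{proof}

\subsection{The borderline flow}

Suppose that $T^s<3$. Then $\liminf_{t\nearrow T^s}a(t)=0$, since otherwise the flow would be a small graph at a definite scale around every point and could be continued. By Lemma \ref{lem:action}, $s+F(T^s)=o(1)$. Recall that $s\geq s_->0$, $F(0)=0$ and $F>0$ on $[1,3]$. So there is $t_-\in(0,1)$, independent of $s$ and of small $\eps$, such that
\[
T^s\in(t_-,1)\qquad\text{or}\qquad T^s\geq3 .
\]
The second alternative holds for $s_+$, because $s_++F>0$ on $[0,3]$. The first holds for $s_-$, because $s_-+F$ takes negative values while $a^2\log(1/a^2)>0$.

Fix $\eps$ so small that these statements hold, and that Lemma \ref{lem:family} holds with $\rho_0^2=t_-/2$ and $\delta=\delta_0$. By continuous dependence on the initial data, the set $\{s:T^s<1\}=\{s:T^s\leq2\}$ is closed. Let $s_*<s_+$ be its maximum.

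By compactness, $H$ is bounded on $[0,t_-]$ uniformly in $s$. Choose $Q_1\geq(\delta_0\rho_0)^{-1}$ larger than this bound. Let $s>s_*$, so that $T^s\geq3$. Suppose that $|H|$ reaches the value $Q_1$ in $B_{\rho_0/2}$, for the first time at some $t_1\leq1$. Then Proposition \ref{prop:runaway} gives $3-t_1\leq Q_1^{-2}\leq1$, which is false. Together with Lemma \ref{lem:family}, this bounds $|H|$ on $L^s_t$ uniformly for $s>s_*$ and $t\leq1$. Letting $s\searrow s_*$, we conclude that
\[
\sup_{t<T}\,\sup_{L^{s_*}_t}|H|<\infty,\qquad T=T^{s_*}<1 .
\]

By Lemma \ref{lem:family} and \eqref{eq:basic}, this flow is embedded for $t<T$, and its only singular point at time $T$ is the origin. The argument for \eqref{eq:adeg} gives $a(t)=O(T-t)$. So every tangent flow there is a graph over $V$ with small gradient away from the origin. Since $H$ is bounded and the neck is connected, the tangent flow is a static cone with constant Lagrangian angle. It is therefore a multiplicity one transverse pair of planes with equal angles, and the singularity is a neck pinch. In case (a) it is degenerate by Theorem \ref{thm:main}, and dilating the ambient torus to $\C^2/\Z[i]^2$ completes the proof. \qed

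\end{document}
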